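\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\p}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\epsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Injectivity radius of K\"ahler manifolds]{On the injectivity radius of K\"ahler manifolds with bounded positive bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete K\"ahler metric on $\C^n$ with nonnegative holomorphic bisectional curvature and scalar curvature at most one has injectivity radius at least a positive constant depending only on $n$. By the recent solution of Yau's uniformization conjecture, the estimate applies to every complete noncompact K\"ahler manifold with bounded positive bisectional curvature. It is the K\"ahler counterpart of the Gromoll--Meyer estimate. We also show that the K\"ahler-Ricci flow starting from such a metric exists for all time with curvature bounded by a dimensional constant, and that the average scalar curvature decays linearly, uniformly in the center.
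\end{abstract}

\maketitle

\section{introduction}

Let $(M^n,g)$ be a complete noncompact K\"ahler manifold of complex dimension $n$ whose holomorphic bisectional curvature is bounded and nonnegative. We write $R$ for the scalar curvature, $V_x(r)$ for the volume of the ball $B_x(r)$, and
$$
k(x,r)=\frac1{V_x(r)}\int_{B_x(r)}R .
$$
A classical estimate, going back to Gromoll and Meyer \cite{GM}, says that a complete noncompact Riemannian manifold with sectional curvature $0<\sec\le1$ has injectivity radius at least $\pi$. Its proof uses an exhaustion by compact convex sets. Under positive bisectional curvature, Busemann functions are only known to be plurisubharmonic, and one is left with the following problem:

{\sl If $(M,g)$ has bounded positive bisectional curvature, is its injectivity radius positive? Is it bounded below in terms of $n$ and $\sup R$?}

The lack of such an estimate has been a standing difficulty in the study of the K\"ahler-Ricci flow
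\begin{equation}\label{krf}
\frac{\p g_{i\bar j}}{\p t}=-R_{i\bar j}
\end{equation}
on these manifolds. To our knowledge, both questions have been open without further hypotheses. The closest results are the following.

{\it (1) If $M$ has maximal volume growth, then the injectivity radius is bounded below in terms of $\sup R$ and the asymptotic volume ratio \cite{CGT}.

(2) If $k(x,r)\le C/(1+r)$ with $C$ independent of $x$, then \eqref{krf} has a long time solution with uniformly bounded curvature \cite{Shi97}; see also \cite{CT08a}. Without this assumption it is known that $k(x,r)\le C(x)/(1+r)$, provided the curvature is positive \cite{CZ} or $M$ is simply connected with no compact factor \cite{NT}.

(3) Suppose \eqref{krf} has a long time solution with uniformly bounded curvature, whose Ricci curvature at some point $p$ is positive and uniformly pinched. Then the injectivity radius at $p$ is bounded below, after rescaling, along a sequence of times tending to infinity \cite{CT}.}

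Result (3) of Chau and Tam is our starting point. Their idea is that a curvature bound along the flow provides local charts of a definite size, and that a contraction produced by the positivity of Ricci curvature forces these charts to be injective. They use it to determine the topology of $M$. We use it to estimate the injectivity radius of the {\it initial} metric at every point. This requires a curvature bound along the flow which depends only on the initial curvature, and most of the paper is spent on that bound. We will prove:

{\it Let $g$ be a complete K\"ahler metric on $\C^n$ with nonnegative bisectional curvature and $R\le1$. Then there are positive constants $c_n,C_n$, depending only on $n$, such that
\begin{itemize}
\item[(i)] $\inj(g)\ge c_n$;
\item[(ii)] \eqref{krf} has a solution for all $t\ge0$, with $R(g(t))\le C_n$ and $\inj(g(t))\ge c_n$;
\item[(iii)] $k(x,r)\le C_n/(1+r)$ for all $x$ and $r$.
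\end{itemize}}

See Theorems \ref{flow} and \ref{inj} and Corollary \ref{decay}. No volume growth, curvature decay or pinching is assumed. In particular, the hypothesis in (2) always holds for these metrics. The rate in (iii) is attained by Hamilton's cigar soliton.

For metrics of positive bisectional curvature there is no loss in working on $\C^n$. Indeed, a recent preprint \cite{OAI} proves Yau's conjecture that a complete noncompact K\"ahler manifold with positive bisectional curvature is biholomorphic to $\C^n$. Combining that statement with the above, we obtain:

{\it Every complete noncompact K\"ahler manifold with positive bisectional curvature and $R\le K$ has injectivity radius at least $c_n/\sqrt K$.}

See Corollary \ref{positive}, which is the only place where \cite{OAI} is used.

The main new ingredient is a second variation argument for holomorphic discs, in the tradition of Synge and Klingenberg. We minimize a weighted area of the disc and vary the minimizer by dilating its parameter. The second variation contains a term of the wrong sign, which comes from the second fundamental form. For our choice of weight, H\"ormander's $L^2$ estimate bounds this term by the curvature term with constant exactly one. Related cancellations underlie Berndtsson's positivity theorems \cite{Ber}, and the argument can be compared with the concavity of the isoperimetric profile proved by Bavard and Pansu \cite{BP}.

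The paper is arranged as follows. In \S2 we prove the resulting area estimate for holomorphic discs. In \S3 we use it to bound the integral of the Ricci form over a disc, by a deformation modeled on Mori's bend and break \cite{Mori}. In \S4 we turn this into estimates for the flow and for the injectivity radius.

\section{an area estimate for holomorphic discs}

We write $\omega=\ii g_{i\bar j}dz^i\wedge d\bar z^j$, $|v|^2=g_{i\bar j}v^i\bar v^j$, $\Delta=g^{i\bar j}\p_i\p_{\bar j}$ and $R=g^{i\bar j}R_{i\bar j}$, and $\Ric$ also denotes the Ricci form. If the bisectional curvature is nonnegative, then $0\le\Ric\le R\omega$ and $|\Rm|\le C_nR$. Constants $c_n,C_n$ depend only on $n$. A constant $C$ may also depend on $g$ and on other fixed data. Constants may change from line to line. In this section and the next we make the following

{\sc Basic Assumption:} {\it $g$ is a complete K\"ahler metric on $M=\C^n$ with nonnegative bisectional curvature and $R\le1$, and each covariant derivative of its curvature is bounded.}

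The last condition will be removed in \S4.

By Ni and Tam \cite{NT}, a complete simply connected K\"ahler manifold with nonnegative bisectional curvature is the holomorphic and isometric product of a compact manifold and a manifold on which $k(o,r)\le C(o)/(1+r)$. On $\C^n$ the compact factor is a point. Hence, fixing $o\in M$,
\begin{equation}\label{NT}
k(o,r)\le \frac{C}{1+r}.
\end{equation}
We use this to construct a penalty function.

\begin{lem}\label{penalty}
Under the {\sc Basic Assumption} the following are true.
\begin{itemize}
\item[(i)] There is a smooth function $q\ge1$, comparable to $1+d(o,\cdot)^2$, such that $\ddb q\le\omega$ and $|\p q|^2\le Cq$.
\item[(ii)] For every $\eta>0$ there is a smooth proper function $p\ge0$ such that
$$
\ddb p\le\eta\,\omega-\Ric,\qquad |\p p|^2\le C(1+p).
$$
\end{itemize}
\end{lem}

\begin{proof}
Let $H(x,y,s)$ be the heat kernel of $\p_s-\Delta$ for the fixed metric $g$. Let $H_0$ be the supremum of $H(o,\cdot,s)$ over $s\ge\frac12$, and put $q=1+\log(H_0/H(o,\cdot,1))$. The growth of $q$ follows from the Gaussian bounds of Li and Yau \cite{LY}. The bound on $\ddb q$ is the Cao--Ni inequality $\ddb\log H+\omega/s\ge0$ \cite{CN}. The gradient bound is Hamilton's estimate, in the noncompact form \cite{Kot}. This proves (i).

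For (ii), let $u(x,s)=\int_MH(x,y,s)R(y)\,dy$ and $U(x,s)=\int_0^su(x,s')\,ds'$. Put $\rho(s)=\Ric+\ddb U(\cdot,s)$. This is a closed form with trace $u$, and $\p_s\rho=\ddb u$. So $\rho$ solves the Hodge heat equation, and it is bounded on finite time intervals. Since the bisectional curvature is nonnegative, $|\rho|$ is a subsolution of the heat equation \cite{MSY}. Also $|\Ric|\le R$. Hence $\rho(s)\le u(\cdot,s)\,\omega$.

Since $g$ has nonnegative Ricci curvature, $H$, $\sqrt s|\nabla H|$ and $s|\p_sH|$ satisfy Gaussian upper bounds. Therefore $0\le u\le1$ and $|\nabla u|\le Cs^{-1/2}$ everywhere, and \eqref{NT} gives
$$
u+\sqrt s\,|\nabla u|+s|\p_su|\le Cs^{-1/2}\qquad\text{at $(x,s)$, whenever } s\ge q(x).
$$
Let $\tau=q+\tau_0$, with $\tau_0$ a large constant, and set $p(x)=\frac\eta2q(x)+U(x,\tau(x))$. Evaluating $\rho$, $u$ and the derivatives of $u$ at $s=\tau(x)$, we get
\begin{align*}
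\ddb p={}&\tfrac\eta2\ddb q+\rho-\Ric+u\,\ddb q\\
&+\ii\,\bigl(\p u\wedge\bar\p q+\p q\wedge\bar\p u+(\p_su)\,\p q\wedge\bar\p q\bigr)\\
\le{}&\bigl(\tfrac\eta2+C\tau_0^{-1/2}\bigr)\omega-\Ric ,
\end{align*}
where $C$ is independent of $\tau_0$. Choose $\tau_0$ so that $C\tau_0^{-1/2}\le\eta/2$. Finally, $p\ge\frac\eta2q$ and $|\p p|\le C\sqrt\tau$.
\end{proof}

Let $D_r=\{|\zeta|<r\}$ and $D=D_1$. Let $d\sigma$ be Lebesgue measure divided by $\pi$, and let $\oint$ denote the mean value over $\p D$. By a {\it disc} we mean a holomorphic map $\phi:D\to M$. It is a {\it closed disc} if it extends holomorphically to a neighborhood of $\overline D$. For a real $(1,1)$-form $\alpha$ we write $\alpha[\phi]=\alpha_{i\bar j}(\phi)(\phi^i)'\overline{(\phi^j)'}$. Define
$$
E(\phi)=\int_D|\zeta|^2|\phi'|^2d\sigma,\qquad A(\phi)=\int_D(1-|\zeta|^2)|\phi'|^2d\sigma,
$$
and let $a(\phi)=E(\phi)+A(\phi)$ be the normalized area. The quantity $E$ mainly measures the part of the disc near its boundary. The next lemma is of the type introduced by Brezis and Merle \cite{BM}.

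\begin{lem}\label{small}
There is an absolute constant $C_0\ge1$ such that every disc of finite area has the following properties.
\begin{itemize}
\item[(i)] If $\int_D\Ric[\phi]\,d\sigma\le\frac12$, then $a(\phi)\le C_0E(\phi)$.
\item[(ii)] If $a(\phi)\le\frac14$, then $|\phi'(0)|^2\le C_0$.
\end{itemize}
\end{lem}

\begin{proof}
In this proof all constants are absolute. We may assume that $\phi$ is not constant. Let $u=|\phi'|^2$, $d\mu=\Ric[\phi]\,d\sigma\le u\,d\sigma$ and $m=\mu(D)$. Put
$$
G(\zeta)=\int_D\log\Bigl|\frac{\zeta-\xi}{1-\bar\xi\zeta}\Bigr|^2d\mu(\xi)\le0 .
$$
The holomorphic sectional curvature in a given direction is at most the Ricci curvature in that direction. So $(\log u)_{\zeta\bar\zeta}\ge-\Ric[\phi]$, and $\log u+G$ is subharmonic. Hence $ue^G$ is subharmonic, and on $D_{1/2}$ we have
\begin{equation}\label{submean}
ue^G\le C\int_{D\setminus D_{1/2}}u\,d\sigma\le CE(\phi).
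\end{equation}
If $k>0$ and $0<2km\le1$, Jensen's inequality gives
$$
e^{-kG(\zeta)}\le\int_D\Bigl(\frac2{|\zeta-\xi|}\Bigr)^{2km}\frac{d\mu(\xi)}m\le\int_D\frac2{|\zeta-\xi|}\,\frac{d\mu(\xi)}m .
$$
So $\int_De^{-kG}d\sigma\le C$, which also holds if $m=0$. Taking $k=1$ and using \eqref{submean} proves (i).

In (ii) we have $m\le\frac14$. Taking $k=2$ gives $\int_{D_{1/2}}u^2d\sigma\le C$. Thus $-G(0)\le\int_D\log|\xi|^{-2}u\,d\sigma\le C$, and \eqref{submean} bounds $u(0)$.
\end{proof}

We can now state the main estimate. Put $c_0=1/(8C_0)$.

\begin{thm}\label{area}
Under the {\sc Basic Assumption}, every closed disc with $A(\phi)\ge\frac18$ satisfies $E(\phi)\ge c_0$.
\end{thm}

\begin{proof}
Suppose that a closed disc $\phi_0$ has $A(\phi_0)\ge\frac18$ and $E(\phi_0)<c_0$. Choose $\eta\in(0,1)$ such that $E(\phi_0)+\eta A(\phi_0)<c_0$, and let $p$ be the function in Lemma \ref{penalty}(ii) for this $\eta$. Put
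$$
w=|\zeta|^2+\eta(1-|\zeta|^2),\qquad P(\phi)=\int_Dp\circ\phi\,d\sigma,
$$
and for $\e>0$ define
$$
\F_\e=E+\eta A+\e P=\int_D\bigl(w|\phi'|^2+\e\,p\circ\phi\bigr)d\sigma .
$$
Let $\mathcal C$ be the class of discs with $a<\infty$, $P<\infty$ and $A\ge\frac18$. Let $m_\e=\inf_{\mathcal C}\F_\e$ for $\e\ge0$. Then $m_\e\downarrow m_0<c_0$ as $\e\downarrow0$, and we only consider $\e>0$ with $m_\e<c_0$.

If $\phi\in\mathcal C$ and $E(\phi)<c_0$, then $a(\phi)\ge\frac18>C_0E(\phi)$. Lemma \ref{small}(i) and $\Ric\le\omega$ then give
\begin{equation}\label{mass}
\int_D\Ric[\phi]\,d\sigma>\frac12,\qquad A(\phi)>\frac12-c_0\ge\frac38 .
\end{equation}
So the constraint $A\ge\frac18$ is inactive at any minimizer.

\smallskip
{\it Step 1: existence of a minimizer.}
Along a minimizing sequence, $a$ and $P$ are bounded. Fix $r_0<1$. For each member of the sequence there is a circle $|\zeta|=r\in(r_0,1)$ on which the mean of $|\phi'|^2+p\circ\phi$ is at most $C/(1-r_0)$. The image of this circle has bounded length and meets a fixed sublevel set of $p$. By completeness it lies in a fixed compact set. By the maximum principle in $\C^n$, the sequence is uniformly bounded on $D_{r_0}$. So a subsequence converges locally uniformly to a disc $\phi=\phi_\e$.

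The functionals $E$ and $P$ are lower semicontinuous. The functional $A$ passes to the limit, because the areas are bounded and its weight vanishes on $\p D$. Hence $\phi\in\mathcal C$ and $\F_\e(\phi)=m_\e$. Since $m_\e\ge m_0+\e P(\phi_\e)$,
\begin{equation}\label{eP}
\e P(\phi_\e)\to0\qquad\text{as }\e\to0 .
\end{equation}

\smallskip
{\it Step 2: regularity at the boundary.}
For $r<1$ close to $1$, the disc $\phi(r\zeta)$ belongs to $\mathcal C$ by \eqref{mass}. Since $w(\zeta/r)\le r^{-2}w(\zeta)$, minimality gives
$$
m_\e\le r^{-2}\int_{D_r}\bigl(w|\phi'|^2+\e\,p\circ\phi\bigr)d\sigma .
$$
Thus the mean of $w|\phi'|^2+\e\,p\circ\phi$ over $D\setminus D_r$ is at most $m_\e$. So there are circles with radii tending to $1$ on which the mean of this function is at most $m_\e$. As in Step 1, $\phi(D)$ lies in a Euclidean ball $B$, on which $g$ is comparable to the Euclidean metric.

The same circles show that $\phi'$ lies in the Hardy space $H^2$. Hence $\phi$ is continuous on $\overline D$, and $\phi'\in L^4(D)$ by Carleman's inequality.

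The rotated disc $\phi^h(\zeta)=\phi(e^{\ii h}\zeta)$ is also a minimizer, and $\frac12(\phi+\phi^h)\in\mathcal C$ for small real $h$. For the rest of this step we use Euclidean norms. The second derivative of the integrand of $\F_\e$ along the linear segment from $\phi$ to $\phi^h$ is at least
$$
C^{-1}|(\phi^h-\phi)'|^2-C|\phi^h-\phi|^2\bigl(1+|\phi'|^2+|(\phi^h)'|^2\bigr).
$$
The value of $\F_\e$ at the midpoint is no smaller than its common value at the endpoints. It follows that
$$
\|(\phi^h-\phi)'\|_{L^2}^2\le C\|\phi^h-\phi\|_{L^4}^2\bigl(1+\|\phi'\|_{L^4}^2\bigr)\le Ch^2 .
$$
Letting $h\to0$, we obtain $\phi''\in L^2(D)$.

\smallskip
{\it Step 3: the first variation.}
Give $\phi^*T^{1,0}M$ the pulled back metric and connection. Write $(V,W)=\int_D\langle V,W\rangle\,d\sigma$, linear in $V$, and $\|V\|^2=(V,V)$. Let $\Pi$ be the orthogonal projection onto the holomorphic $L^2$ sections. Put
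$$
X=\zeta\phi',\qquad Y=\zeta\nabla_\zeta X,\qquad Z=\bigl(g^{i\bar j}p_{\bar j}\,\p_i\bigr)\circ\phi .
$$
These sections are in $L^2$ by Step 2, and $X$ is holomorphic.

Let $V:D\to\C^n$ be a polynomial, and consider $\phi+sV$ with $s\in\C$. Since $g$ is K\"ahler, at $s=0$ we have
$$
\p_s|\phi'|^2=\langle\nabla_\zeta V,\phi'\rangle=\p_\zeta\langle V,\phi'\rangle .
$$
We integrate by parts, and use the identity $\int_D\zeta h_\zeta\,d\sigma=\int_D\bar\zeta h_{\bar\zeta}\,d\sigma$, valid for $h\in W^{1,1}(D)$, with $h=\langle V,X\rangle$. This gives
\begin{equation}\label{first}
\p_sA=(V,X),\qquad \p_sE=(V,Y),\qquad \p_sP=(V,Z).
\end{equation}
Polynomials are dense in the space of holomorphic $L^2$ sections. Therefore
\begin{equation}\label{EL}
\Pi Y=-\eta X-\e\,\Pi Z .
\end{equation}

\smallskip
{\it Step 4: the second variation.}
Let $\Theta=[\nabla_\zeta,\nabla_{\bar\zeta}]$. Then $\langle\Theta v,v\rangle=\Rm(\phi',\overline{\phi'},v,\bar v)\ge0$ for every $v$. Put
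$$
I=\int_D\Rm(X,\bar X,X,\bar X)\,d\sigma=\int_D|\zeta|^2\langle\Theta X,X\rangle\,d\sigma .
$$
We claim that
\begin{equation}\label{Hormander}
\|Y-\Pi Y\|^2\le I .
\end{equation}
Indeed, $\nabla_{\bar\zeta}Y=-\zeta\Theta X$. For a smooth section $W$ with compact support in $D$, we have $\|\nabla_\zeta W\|^2=\|\nabla_{\bar\zeta}W\|^2+(\Theta W,W)$. The Cauchy--Schwarz inequality for the nonnegative form $\Theta$ gives
$$
|(\zeta\Theta X,W)|^2\le I\,(\Theta W,W)\le I\,\|\nabla_\zeta W\|^2 .
$$
By the Riesz representation theorem, there is $Y_0\in L^2$ with $\|Y_0\|^2\le I$ and $\nabla_{\bar\zeta}Y_0=-\zeta\Theta X$ weakly. Then $Y-Y_0$ is holomorphic, and \eqref{Hormander} follows.

Now let $J(s)=\F_\e(\phi(e^s\zeta))$ for $\operatorname{Re}s\le0$. This function depends only on $\operatorname{Re}s$. For $\operatorname{Re}s<0$ it is smooth, the variation field is $X$, and
\begin{align*}
\p_sJ&=(X,\,Y+\eta X+\e Z),\\
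\p_s\p_{\bar s}J&=\|Y\|^2-I+\eta(X,Y)+\e\int_D|\zeta|^2(p\circ\phi)_{\zeta\bar\zeta}\,d\sigma .
\end{align*}
Here the right hand sides are evaluated on the dilated disc, and $(X,Y)=\p_sE$ is real. By Step 2, each integrand is the dilate of a fixed $L^1$ function. So both expressions extend continuously to $s=0$.

At $s=0$ the first expression vanishes by \eqref{EL}. Since $J(s)\ge J(0)$ for small negative $s$, the second is nonnegative there. By \eqref{Hormander} and \eqref{EL},
\begin{align*}
\|Y\|^2-I+\eta(X,Y)&\le(\Pi Y+\eta X,\,\Pi Y)\\
&=\e\eta\,(Z,X)+\e^2\|\Pi Z\|^2 .
\end{align*}
Moreover,
$$
(X,Z)=\int_D\zeta\,(p\circ\phi)_\zeta\,d\sigma=\int_D(1-|\zeta|^2)(p\circ\phi)_{\zeta\bar\zeta}\,d\sigma,
$$
which is real. After dividing by $\e$ we obtain
$$
0\le\int_Dw\,(p\circ\phi)_{\zeta\bar\zeta}\,d\sigma+\e\|Z\|^2 .
$$
We now use Lemma \ref{penalty}(ii), the bound $w\ge\eta$, and \eqref{mass}:
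$$
0\le\eta\,m_\e-\frac\eta2+C\e\bigl(1+P(\phi_\e)\bigr)\le-\frac{3\eta}8+C\e\bigl(1+P(\phi_\e)\bigr).
$$
The constant $C$ is independent of $\e$. For small $\e$ this contradicts \eqref{eP}.
\end{proof}

For a closed disc $\phi$ and a real $(1,1)$-form $\alpha$, let
$$
T_\alpha(\phi)=\int_D\log|\zeta|^{-2}\,\alpha[\phi]\,d\sigma
$$
be the Nevanlinna characteristic. If $\alpha=\ddb h$, Jensen's formula reads $T_\alpha(\phi)=\oint h\circ\phi-h(\phi(0))$.

\begin{cor}\label{derivative}
Under the {\sc Basic Assumption}, every closed disc satisfies
$$
\log\bigl(1+|\phi'(0)|^2\bigr)\le C_1\bigl(1+\sqrt{T_\omega(\phi)}\bigr),
$$
where $C_1$ is an absolute constant.
\end{cor}

\begin{proof}
For $t\le0$, let $a(t)$, $A(t)$ and $E(t)$ be the values of $a$, $A$ and $E$ on the disc $\phi(e^{t/2}\zeta)$. Fubini's theorem gives
$$
T_\omega(\phi)=\int_{-\infty}^0a(t)\,dt,\qquad A(t)=\int_{-\infty}^te^{s-t}a(s)\,ds .
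$$
Hence $A'(t)=a(t)-A(t)=E(t)\ge0$.

Let $t_1=\log(2C_0)-\log|\phi'(0)|^2$. We may assume that $t_1<-1$. By Lemma \ref{small}(ii), $a(t_1)>\frac14$. Since $a$ is nondecreasing, $A(t_1+1)\ge\frac14(1-e^{-1})>\frac18$. By Theorem \ref{area}, $A'\ge c_0$ on $[t_1+1,0]$. Therefore $T_\omega(\phi)\ge\frac12c_0(t_1+1)^2$.
\end{proof}

\section{Ricci curvature along holomorphic discs}

A disc along which the Ricci form has large integral admits a deformation which is small on the boundary but changes the derivative at the center by a large amount. We play this against Corollary \ref{derivative}. Since $M=\C^n$, we can write
$$
\omega=\ddb\psi,\qquad \Ric=\ddb f,\qquad f=-\log\det(g_{i\bar j}),
$$
with $\psi$ and $f$ smooth on $M$.

\begin{prop}\label{bend}
Under the {\sc Basic Assumption}, for every $\lambda\ge1$ and every closed disc $\phi_0$,
$$
T_\omega(\phi_0)-\lambda T_{\Ric}(\phi_0)\ge-C_n\lambda^2 .
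$$
\end{prop}

\begin{proof}
For a large constant $L$, let $\Omega=\{q<L\}$, which is relatively compact. On $\Omega$ put $b=-\log(1-q/L)\ge0$. By Lemma \ref{penalty}(i), $\ddb b\le CL^{-1}e^{2b}\omega$, with $C$ independent of $L$. Fix $L$ so large that $\phi_0(\overline D)\subset\Omega$ and
\begin{equation}\label{barrier}
2n\lambda\,\ddb b\le\tfrac1{16}e^{2b}\omega,\qquad 2n\lambda\oint b\circ\phi_0\le1 .
\end{equation}
Let $\mathcal D$ be the class of closed discs with $\phi(0)=\phi_0(0)$ and $\phi(\p D)\subset\Omega$. On $\mathcal D$ define
$$
\G(\phi)=T_\omega(\phi)-\lambda T_{\Ric}(\phi)+2n\lambda\oint b\circ\phi-\log\bigl(1+|\phi'(0)|^2\bigr).
$$
All these discs lie in a fixed Euclidean ball. By Jensen's formula and Cauchy's estimate, $\G$ is bounded below.

Let $\phi\in\mathcal D$. By the Wiener--Masani factorization (see \cite{Don}), $\phi^*T^{1,0}M$ has a frame $e_1,\dots,e_n$ which is continuous on $\overline D$, holomorphic on $D$, and orthonormal on $\p D$ for the metric $e^{2b}g$. The function $\log|\det(e_1,\dots,e_n)|^2$ is harmonic, and its boundary values are $(f-2nb)\circ\phi$. Hence
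$$
\log|e_1\wedge\dots\wedge e_n|_g^2(0)=T_{\Ric}(\phi)-2n\oint b\circ\phi .
$$
By Hadamard's inequality, one of the $e_j$ has $\log|e_j(0)|^2$ at least $1/n$ times this number. Dilating this $e_j$ slightly, we obtain a $\C^n$-valued function $V$, holomorphic near $\overline D$, such that
\begin{equation}\label{V}
\begin{gathered}
|V|^2_{g(\phi)}\le2e^{-2b(\phi)}\quad\text{on }\p D,\\
\log|V(0)|^2\ge\frac1nT_{\Ric}(\phi)-2\oint b\circ\phi .
\end{gathered}
\end{equation}

Consider $\phi_s=\phi+s\zeta V$ for $s\in\C$. On $\p D$ the Euclidean norm of $V$ is at most $Ce^{-b(\phi)}$, where $C$ depends on $\Omega$ but not on $\phi$. Also, $e^{-b}=1-q/L$ is the restriction of a smooth function on $\C^n$. So there is $s_0\in(0,1]$, {\it independent of $\phi$}, such that $s_0|V(0)|\le1$ and the following holds. For $|s|\le s_0$ we have $\phi_s\in\mathcal D$, and on $\p D$
$$
e^{-b(\phi_s)}\ge\tfrac12e^{-b(\phi)},\qquad g(\phi_s)\le2g(\phi).
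$$

We estimate $\p_s\p_{\bar s}$ of each term of $\G(\phi_s)$ for $|s|\le s_0$, using Jensen's formula for the first two. The first term contributes at most $4$. The second contributes at most $0$, since $\Ric\ge0$. The third contributes at most $1$, by \eqref{barrier}. Since $\phi_s'(0)=\phi'(0)+sV(0)$ and $1+|\phi_s'(0)|^2\le3(1+|\phi'(0)|^2)$, we obtain
$$
\p_s\p_{\bar s}\G(\phi_s)\le5-\frac{|V(0)|^2}{9(1+|\phi'(0)|^2)^2}.
$$

Now choose $\phi$ with $\G(\phi)<\inf_{\mathcal D}\G+s_0^2$. If the right hand side above were at most $-1$, the mean of $\G(\phi_s)$ over $|s|=s_0$ would be at most $\G(\phi)-s_0^2$, which is impossible. So $|V(0)|^2\le54(1+|\phi'(0)|^2)^2$, and \eqref{V} gives
$$
T_{\Ric}(\phi)-2n\oint b\circ\phi\le n\log54+2n\log\bigl(1+|\phi'(0)|^2\bigr).
$$
Together with Corollary \ref{derivative}, this yields
$$
\G(\phi)\ge T_\omega(\phi)-C_n\lambda\bigl(1+\sqrt{T_\omega(\phi)}\bigr)\ge-C_n\lambda^2 .
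$$
Finally, $T_\omega(\phi_0)-\lambda T_{\Ric}(\phi_0)\ge\G(\phi_0)-1\ge\G(\phi)-2$.
\end{proof}

\begin{cor}\label{envelope}
Under the {\sc Basic Assumption}, for every $\lambda\ge1$ there is a plurisubharmonic function $v$ on $M$ with
$$
\psi-\lambda f-C_n\lambda^2\le v\le\psi-\lambda f .
$$
\end{cor}

\begin{proof}
Poletsky's theorem \cite{Pol} says that if $h$ is continuous on $\C^n$, then
$$
v(x)=\inf\Bigl\{\oint h\circ\phi:\ \phi\text{ a closed disc},\ \phi(0)=x\Bigr\}
$$
is plurisubharmonic or identically $-\infty$. Take $h=\psi-\lambda f$. Constant discs give the upper bound. Jensen's formula and Proposition \ref{bend} give the lower bound.
\end{proof}

\section{long time solutions and the injectivity radius}

We recall some standard facts about a complete K\"ahler metric $g$ with nonnegative bisectional curvature and $R\le1$.

\begin{itemize}
\item[(a)] By Shi \cite{Shi89,Shi97}, \eqref{krf} has a complete K\"ahler solution $g(t)$ with $g(0)=g$ on a maximal interval $[0,T_{\max})$, with bounded curvature on compact subintervals. The bisectional curvature stays nonnegative, and for $t>0$ all covariant derivatives of the curvature are bounded. There is $t_0=t_0(n)\in(0,T_{\max})$ such that $R\le2$ on $[0,t_0]$.
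\item[(b)] If $T_{\max}<\infty$, then the metrics $g(t)$ are not uniformly equivalent to $g$ on $[0,T_{\max})$. This follows from \cite{Shi97}, or from the interior estimates of \cite{SW} applied in the local holomorphic charts of \cite[Lemma 2.2]{CT}.
\item[(c)] Cao's Harnack inequality \cite{Cao92} gives $\p_tR_{i\bar j}+g^{k\bar l}R_{i\bar l}R_{k\bar j}+R_{i\bar j}/t\ge0$. So at each point, the eigenvalues of $t\Ric(t)$ with respect to $g(t)$ are nondecreasing in $t$. See \cite[Theorem 6.1]{CT08a}.
\item[(d)] If the manifold is simply connected, then by Cao \cite{Cao04} the solution is the product of a flat $\C^k$, $k\ge0$, and a solution with positive Ricci curvature for $t>0$.
\end{itemize}

Along the flow we put
$$
F(x,t)=\log\frac{\det g(x,0)}{\det g(x,t)}=\int_0^tR(x,s)\,ds,\qquad \Phi(x,t)=\int_0^tF(x,s)\,ds .
$$
Both functions are nonnegative. With $\omega$ and $\Ric$ still denoting the forms of the initial metric, we have
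\begin{equation}\label{potential}
\Ric(t)=\Ric+\ddb F,\qquad \omega(t)=\omega-t\Ric-\ddb\Phi .
\end{equation}

\begin{thm}\label{flow}
Let $g$ be a complete K\"ahler metric on $\C^n$ with nonnegative bisectional curvature and $R\le1$. Then $T_{\max}=\infty$, and $R(x,t)\le C_n$ for all $x$ and all $t\ge0$.
\end{thm}

\begin{proof}
By (a) we may replace $g$ by $2g(t_0)$, and so we may make the {\sc Basic Assumption}. Fix $t_1<T_{\max}$ and put $\lambda=2t_1+1$. Let $v$ be given by Corollary \ref{envelope}, and let
$$
S=(\lambda-t)F+\Phi-nt-(\psi-\lambda f).
$$
Write $\Delta_t$ and $\tr_t$ for the Laplacian and the trace of $g(t)$. By \eqref{potential},
$$
(\p_t-\Delta_t)F=\tr_t\Ric,\qquad(\p_t-\Delta_t)\Phi=F+n-\tr_t(\omega-t\Ric).
$$
Since $\Delta_t(\psi-\lambda f)=\tr_t(\omega-\lambda\Ric)$, it follows that $(\p_t-\Delta_t)S=0$.

The function $S+v$ is upper semicontinuous and bounded above on $M\times[0,t_1]$, and it is nonpositive at $t=0$. We claim that it is nonpositive for all $t\le t_1$. On $[0,t_1]$ the metrics are uniformly equivalent, so $\Delta_tq\le\tr_t\omega\le C$. For $\kappa>0$, the function
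$$
S+v-\kappa\bigl(q+(C+1)t\bigr)
$$
attains its maximum. Suppose this happens at a positive time. At the maximum point, $\kappa q-S$ plus a constant touches the plurisubharmonic function $v$ from above. Hence $\Delta_tS\le\kappa\Delta_tq\le\kappa C$ there. On the other hand $\p_tS\ge\kappa(C+1)$, which is a contradiction. So the maximum is attained at $t=0$, and letting $\kappa\to0$ proves the claim.

The lower bound for $v$ now gives $(\lambda-t_1)F(x,t_1)\le nt_1+C_n\lambda^2$. Thus
$$
F(x,t)\le C_n(1+t)\qquad\text{for all }t<T_{\max}.
$$
Since $g(t)\le g$, we have $e^{-F}g\le g(t)\le g$. By (b), $T_{\max}=\infty$. By (c), $tR(x,t)$ is nondecreasing, so
$$
t\,R(x,t)\log2\le\int_t^{2t}R(x,s)\,ds\le C_n(1+2t).
$$
This bounds $R$ for $t\ge t_0$, and (a) bounds it for $t\le t_0$.
\end{proof}

We can now carry out the argument suggested by \cite{CT}. There, injectivity of the local charts at large times is obtained by contracting them along an approximate soliton vector field. Here we let the flow itself do the contracting. This needs no pinching, and the uniform curvature bound allows us to carry the conclusion back to the initial time.

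\begin{thm}\label{inj}
Let $g$ be a complete K\"ahler metric on $\C^n$ with nonnegative bisectional curvature and $R\le1$. Then $\inj(g(t))\ge c_n$ for all $t\ge0$. In particular, $\inj(g)\ge c_n$.
\end{thm}

\begin{proof}
By (d), it suffices to consider the factor $(N,h(t))$ with positive Ricci curvature, which is simply connected. By Theorem \ref{flow}, there is $r_0=r_0(n)>0$ such that the conjugate radius of $h(t)$ is at least $r_0$ for all $t\ge0$.

Let $\nu(y)>0$ be the least eigenvalue of the Ricci curvature of $h(1)$ at $y$. By (c), the Ricci curvature of $h(t)$ at $y$ is at least $\nu(y)/t$ for $t\ge1$. Hence
\begin{equation}\label{shrink}
h(y,t)\le t^{-\nu(y)}h(y,1)\qquad\text{for } t\ge1 .
\end{equation}
So $h(t)\to0$ uniformly on compact sets.

Suppose that for some $t_1\ge0$ there is a nonconstant geodesic loop $\gamma$ of $h(t_1)$, based at $x$, with length less than $r_0$. Since $h(t)$ is nonincreasing, $\gamma$ has length less than $r_0$ for all $t\ge t_1$. So it lifts through the exponential map $\exp^t_x$ of $h(t)$ to a path starting at $0\in T_xN$. The endpoint $y(t)$ of the lift depends continuously on $t$ and satisfies $\exp_x^ty(t)=x$. The maps $\exp^t_x$ are injective near $0$, locally uniformly in $t$. Therefore the set $\{t\ge t_1:y(t)=0\}$ is both open and closed. It does not contain $t_1$, because a geodesic lifts to a radial segment. Hence it is empty.

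On the other hand, choose a piecewise smooth homotopy from $\gamma$ to the constant loop, fixing the base point. By \eqref{shrink}, for large $t$ every loop in this homotopy has $h(t)$-length less than $r_0$. The whole homotopy then lifts through $\exp_x^t$, and the endpoint of the lift stays constant. So $y(t)=0$, a contradiction.

Thus there are no geodesic loops of length less than $r_0$. By Klingenberg's lemma, $\inj(h(t))\ge r_0/2$ for all $t\ge0$.
\end{proof}

\begin{cor}\label{decay}
Let $g$ be a complete K\"ahler metric on $\C^n$ with nonnegative bisectional curvature and $R\le1$. Then $k(x,r)\le C_n/(1+r)$ for all $x$ and $r$.
\end{cor}

\begin{proof}
By Theorem \ref{flow}, $0\le\Phi\le C_nt^2$. Taking the trace of the second equation in \eqref{potential} with respect to $g$ gives $tR\le n-\Delta\Phi$, where $R$ is the initial scalar curvature. By \cite{CC} there is a cutoff function $0\le\chi\le1$, equal to $1$ on $B_x(r)$ and supported in $B_x(2r)$, with $|\Delta\chi|\le C_nr^{-2}$. Integrating against $\chi$, we get
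$$
t\int_{B_x(r)}R\le\bigl(n+C_nt^2r^{-2}\bigr)V_x(2r).
$$
Take $t=r$ and use volume comparison to obtain $k(x,r)\le C_n/r$. Since also $k(x,r)\le1$, the corollary follows.
\end{proof}

By the theorem of \cite{OAI} stated in the introduction, and by scaling, we have the following.

\begin{cor}\label{positive}
Let $(M^n,g)$ be a complete noncompact K\"ahler manifold with positive holomorphic bisectional curvature and $R\le K$. Then
$$
\inj(M,g)\ge\frac{c_n}{\sqrt K},\qquad k(x,r)\le\frac{C_n\sqrt K}{r}\quad\text{for all $x$ and $r$}.
$$
The K\"ahler-Ricci flow starting from $g$ exists for all time, with scalar curvature at most $C_nK$ and injectivity radius at least $c_n/\sqrt K$.
\end{cor}

\begin{rem}
When the curvature is only nonnegative, some hypothesis on the underlying manifold is needed. Flat cylinders have arbitrarily small injectivity radius, and the flow on $\C\times\mathbb{CP}^1$ becomes singular in finite time. Our argument does not determine the best value of $c_n$.
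\end{rem}

\begin{thebibliography}{99}

\bibitem{BP} C. Bavard and P. Pansu, {\it Sur le volume minimal de $\mathbb R^2$}, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986).

\bibitem{Ber} B. Berndtsson, {\it Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. {\bf 169} (2009).

\bibitem{BM} H. Brezis and F. Merle, {\it Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations {\bf 16} (1991).

\bibitem{Cao92} H.-D. Cao, {\it On Harnack's inequalities for the K\"ahler-Ricci flow}, Invent. Math. {\bf 109} (1992).

\bibitem{Cao04} H.-D. Cao, {\it On dimension reduction in the K\"ahler-Ricci flow}, Comm. Anal. Geom. {\bf 12} (2004).

\bibitem{CN} H.-D. Cao and L. Ni, {\it Matrix Li-Yau-Hamilton estimates for the heat equation on K\"ahler manifolds}, Math. Ann. {\bf 331} (2005).

\bibitem{CT08a} A. Chau and L.-F. Tam, {\it On the Steinness of a class of K\"ahler manifolds}, J. Differential Geom. {\bf 79} (2008).

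\bibitem{CT} A. Chau and L.-F. Tam, {\it On the simply connectedness of non-negatively curved K\"ahler manifolds and applications}, Trans. Amer. Math. Soc. {\bf 363} (2011); arXiv version of June 2008.

\bibitem{CC} J. Cheeger and T. H. Colding, {\it Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. {\bf 144} (1996).

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, {\it Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. {\bf 17} (1982).

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, {\it Volume growth and curvature decay of positively curved K\"ahler manifolds}, Q. J. Pure Appl. Math. {\bf 1} (2005).

\bibitem{Don} S. K. Donaldson, {\it Boundary value problems for Yang-Mills fields}, J. Geom. Phys. {\bf 8} (1992).

\bibitem{GM} D. Gromoll and W. Meyer, {\it On complete open manifolds of positive curvature}, Ann. of Math. {\bf 90} (1969).

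\bibitem{Kot} B. Kotschwar, {\it Hamilton's gradient estimate for the heat kernel on complete manifolds}, Proc. Amer. Math. Soc. {\bf 135} (2007).

\bibitem{LY} P. Li and S.-T. Yau, {\it On the parabolic kernel of the Schr\"odinger operator}, Acta Math. {\bf 156} (1986).

\bibitem{MSY} N. Mok, Y.-T. Siu and S.-T. Yau, {\it The Poincar\'e-Lelong equation on complete K\"ahler manifolds}, Compositio Math. {\bf 44} (1981).

\bibitem{Mori} S. Mori, {\it Projective manifolds with ample tangent bundles}, Ann. of Math. {\bf 110} (1979).

\bibitem{NT} L. Ni and L.-F. Tam, {\it Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. {\bf 64} (2003).

\bibitem{OAI} OpenAI, {\it Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint, September 2026, github.com/openai/math.

\bibitem{Pol} E. A. Poletsky, {\it Holomorphic currents}, Indiana Univ. Math. J. {\bf 42} (1993).

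\bibitem{SW} M. Sherman and B. Weinkove, {\it Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. {\bf 257} (2012).

\bibitem{Shi89} W.-X. Shi, {\it Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. {\bf 30} (1989).

\bibitem{Shi97} W.-X. Shi, {\it Ricci flow and the uniformization on complete noncompact K\"ahler manifolds}, J. Differential Geom. {\bf 45} (1997).

\end{thebibliography}

\end{document}
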